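# ON THE EXISTENCE OF NONUNIFORMLY HYPERBOLIC COCYCLES OVER APERIODIC SYSTEMS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We answer a question of Walters from 1986: every uniquely ergodic homeomorphism with nonatomic invariant measure carries a nonuniform continuous $SL(2,\mathbb R)$ cocycle. Such cocycles are in fact dense outside the uniformly hyperbolic ones. We also obtain a version for Schrödinger operators. Over any nonatomic ergodic measure, a dense set of continuous potentials has positive Lyapunov exponent at all energies, Anderson localization, and finitely many spectral gaps.

## CONTENTS

1. Introduction
2. Preliminary lemmas
3. Proofs of main results
4. Final remarks

## 1. INTRODUCTION

Let $f:X\to X$ be a homeomorphism of a compact metric space. A *cocycle* is a continuous map $A:X\to SL(2,\mathbb R)$, and we write $A^n(x)=A(f^{n-1}x)\cdots A(x)$. Spaces of continuous maps carry the uniform topology. The cocycle is *uniformly hyperbolic* if for some $C>0$ and $\sigma>1$

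$$(1)\qquad \|A^n(x)\|\ge C\sigma^n\quad\text{for all }x\in X,\ n\ge1 .$$

This is an open condition, equivalent to the existence of a continuous invariant splitting into expanded and contracted lines [24]. The *Lyapunov exponent* for an invariant probability measure $\mu$ is

$$(2)\qquad L(A,\mu)=\lim_{n\to\infty}\frac1n\int\log\|A^n\|\,d\mu=\inf_{n\ge1}\frac1n\int\log\|A^n\|\,d\mu .$$

When $f$ is uniquely ergodic, $A$ is called *uniform* if $\frac1n\log\|A^n\|$ converges uniformly on $X$. Walters [23] asked whether every uniquely ergodic homeomorphism with nonatomic invariant measure has a nonuniform continuous cocycle with values in $GL(2,\mathbb R)$.

Examples over particular systems are due to Herman [14] and Walters [23]; see also [12, 15]. Lin and Tian [16] treated minimal systems on connected spaces that are not totally uniquely ergodic or not topologically weakly mixing. There are also results in the opposite direction. Locally constant cocycles over Boshernitzan subshifts are uniform [11], and so are generic cocycles over finite-dimensional, minimal, uniquely ergodic systems [4]. Positive exponents are dense [3], but the approximating cocycles given by that theorem may be uniformly hyperbolic. To our knowledge the general question has remained open.

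**Theorem A.** *Let $f$ be uniquely ergodic with nonatomic invariant measure. Then $f$ has nonuniform cocycles. Their closure is exactly the set of cocycles that are not uniformly hyperbolic.*

Unique ergodicity is not needed for the construction. From now on $\mathcal M$ is a set of invariant probability measures of one of the following two kinds.

(a) $\mathcal M=\{\mu\}$, where $\mu$ is ergodic and nonatomic, and $f$ is arbitrary.

(b) $\mathcal M$ consists of all invariant probability measures, $f$ has no periodic points, and $X$ has a basis of open sets whose boundaries have zero measure for every $\mu\in\mathcal M$.

The condition on boundaries is automatic when $X$ is finite-dimensional and $f$ has no periodic points [17].

**Theorem B.** *Every cocycle that is not uniformly hyperbolic is a limit of cocycles $B$ that are not uniformly hyperbolic and satisfy $\inf_{\mu\in\mathcal M}L(B,\mu)>0$.*

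More can be said for Schrödinger operators. Given $V\in C(X,\mathbb R)$, define on $\ell^2(\mathbb Z)$

$$(H_x\psi)_j=\psi_{j+1}+\psi_{j-1}+V(f^jx)\psi_j .$$

Let $L_V(E,\mu)$ be the exponent of the cocycle $S(E-V(x))$, where $S(a)=\begin{pmatrix}a&-1\\1&0\end{pmatrix}$. For an ergodic measure the spectrum of $H_x$ is almost surely constant [9].

**Theorem C.** *Fix an ergodic $\mu_0\in\mathcal M$. A dense set of $V\in C(X,\mathbb R)$ has all of the following properties.*

1. *$L_V$ is continuous on $\mathbb R\times\mathcal M$ and bounded below by a positive constant.*
2. *For every ergodic $\mu\in\mathcal M$ and $\mu$ almost every $x$, the operator $H_x$ has pure point spectrum, and each eigenfunction $\psi$, with eigenvalue $E$, satisfies*
$$\lim_{|j|\to\infty}\frac1{|j|}\log(|\psi_j|+|\psi_{j+1}|)=-L_V(E,\mu).$$
3. *The $\mu_0$ almost sure spectrum is a finite union of nondegenerate intervals.*

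**Corollary D.** *For any nonatomic ergodic measure there are continuous potentials of arbitrarily small norm that have properties 1 and 2 and whose almost sure spectrum is a single interval. This applies to every irrational rotation, every minimal skew-shift and every Sturmian subshift.*

For minimal translations of Cantor groups, the density of property 1 is due to Avila [2], whose examples have spectrum of zero measure. Pöschel [19] constructed large limit-periodic potentials with localized eigenfunctions. Damanik and Gorodetski [10] proved that pure point spectrum is dense among limit-periodic operators, and that small quasi-periodic potentials can have pure point spectrum for some phases. Generic behavior is quite different: over an irrational rotation, a generic continuous potential has Cantor spectrum [5] and almost surely no eigenvalues [6].

Under a mild condition on recurrence, positive exponents can be obtained with smooth functions.

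**Theorem E.** *In case (a), suppose that $X$ is a closed manifold and that for some $C,\tau>0$*

$$(3)\qquad \mu\{x:\operatorname{dist}(f^jx,x)\le r\}\le Cj^\tau r^{1/\tau}\quad\text{for all }j\ge1,\ r>0 .$$

*Then the cocycles $B$ in Theorem B can be chosen $C^\infty$, and the $C^\infty$ potentials with $\inf_E L_V(E,\mu)>0$ are dense in $C(X,\mathbb R)$.*

Condition (3) holds for Diophantine translations and skew-shifts, and for hyperbolic toral automorphisms with Lebesgue measure.

Our uniformity estimates adapt the argument by which Alves, Araújo and Saussol [1] pass from expansion on a set of total probability to uniform expansion; see [12, 22] for related results. It combines compactness of the invariant measures with a finite cover by neighborhoods on which a finite orbit block is good, and then concatenates such blocks. We use similar steps to build a continuous function that imitates independent noise for all measures in $\mathcal M$ at once.

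Noise makes the exponent positive. We replace part of it by the imitation, and the remaining noise keeps the exponent almost unchanged. After infinitely many replacements no noise is left. The stabilizing effect of noise on exponents goes back to Young [25], and perturbations in layers of decreasing size are used in [2, 10].

## 2. Preliminary lemmas

Call a Borel set *null* if it has zero measure for every $\mu\in\mathcal M$. In both cases (a) and (b), the set $\mathcal M$ is weak* compact and contains the ergodic components of its elements, the periodic points form a null set, and $X$ has a basis of open sets with null boundary. In case (a) the last property holds because only countably many spheres with a given center have positive measure. The Borel sets with null boundary form an $f$ invariant algebra $\mathcal A$.

A *family* $P$ is a weak* continuous map $\mu\mapsto P^\mu$ from $\mathcal M$ to the probability measures on some compact metric space. We write $P_i\Rightarrow P$ if $\int\Phi\,dP_i^\mu\to\int\Phi\,dP^\mu$ uniformly in $\mu$, for each continuous $\Phi$. The convergence is then also uniform over compact sets of functions $\Phi$.

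The first two lemmas are analogues of the two steps of [1, Section 2], in the form we need.

**Lemma 2.1.** *If $P_i\Rightarrow P$ and the closed sets $Z_i$ decrease to $Z$, then*
$$\limsup_{i\to\infty}\ \sup_\mu P_i^\mu(Z_i)\le\sup_\mu P^\mu(Z).$$
*In particular, a closed null subset of $X$ has open neighborhoods $O$ with $\sup_\mu\mu(O)$ arbitrarily small.*

*Proof.* Choose $\mu_i$ realizing the upper limit along a subsequence, and assume that $\mu_i\to\mu$. Along this subsequence $P_i^{\mu_i}\to P^\mu$, so the upper limit is at most $P^\mu(Z_j)$ for every $j$. Let $j\to\infty$. For the last assertion take $P_i^\mu=P^\mu=\mu$, and let $Z_i$ be the closed $1/i$ neighborhood of the set. $\square$

**Lemma 2.2.** *Let $b_n\ge0$ be continuous functions on a compact space, with $b_{m+n}\le b_m+b_n$. If $b_n/n\to0$ pointwise, then $b_n/n\to0$ uniformly.*

*Proof.* Given $\delta>0$, each point has a neighborhood on which $b_N<\delta N$ for some $N$. Take a finite subcover, and let $\overline N$ be the largest $N$ that occurs. Cutting $n$ into blocks of length $N$ gives $b_n\le\delta n+\overline N\max b_1$ everywhere. $\square$

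Let $d\in\{1,2\}$, give $\mathbb R^d$ the maximum norm, and put
$$Q=[-1,1]^d,\qquad Y=X\times Q^{\mathbb Z},\qquad F(x,(\omega_j)_j)=(fx,(\omega_{j+1})_j).$$
Let $\lambda$ be the law of a sequence $\eta=(\eta_j)_{j\in\mathbb Z}$ of independent variables uniformly distributed in $Q$. For a function $u$ on $X$ write $\bar u(x)=(u(f^jx))_{j\in\mathbb Z}$.

**Lemma 2.3.** *There are $\sigma_i\in C(X,Q)$ such that, for every $\Phi\in C(Y)$,*
$$\sup_{\mu\in\mathcal M}\left|\int\Phi(x,\bar\sigma_i(x))\,d\mu-\int\Phi\,d(\mu\times\lambda)\right|\longrightarrow0 .$$

*Proof.* By density and a diagonal argument, it suffices to treat finitely many functions $\Phi_1,\dots,\Phi_p$ of $(x,\omega_{-r},\dots,\omega_r)$, and to find one $\sigma$ with errors at most $5\delta$, where $\delta>0$ is given. Subtracting a function of $x$ does not change the error. So we may assume that $\int\Phi_l(x,\cdot)\,d\lambda=0$ for all $x$ and, after scaling, that $|\Phi_l|\le1$.

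We first find good blocks. For fixed $x$, the variables $\Phi_l(F^j(x,\cdot))$ have mean zero, and two of them are independent when their indices differ by more than $2r$. Hence
$$\int\sum_{l=1}^p\Big|\sum_{j=0}^{n-1}\Phi_l(F^j(x,\omega))\Big|^2d\lambda(\omega)\le p(4r+1)n .$$
Fix $N$ larger than $p(4r+1)/\delta^2$ and $4r/\delta$. For each $x$ and $n\ge N$ there is $\omega$ with

$$(4)\qquad\Big|\sum_{j=0}^{n-1}\Phi_l(F^j(x,\omega))\Big|<\delta n,\qquad l=1,\dots,p .$$

The same $\omega$ works in a neighborhood of $x$. By compactness there is a finite partition of $X$ into sets $D\in\mathcal A$, together with sequences $\omega^{D,n}$ for $N\le n<2N$, such that (4) holds for $\omega=\omega^{D,n}$ and all $x\in D$.

Next we cut orbits into blocks, using the usual marker construction (compare [17]). By Lemma 2.1 there is a compact set $X_0$, containing no point of period less than $N$, with $\mu(X\setminus X_0)<\delta/(2N+1)$ for all $\mu\in\mathcal M$. Cover $X_0$ by open sets $O_1,\dots,O_q\in\mathcal A$, each disjoint from its first $N-1$ images. Put
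$$T_1=O_1,\qquad T_{k+1}=T_k\cup\Big(O_{k+1}\setminus\bigcup_{|j|<N}f^jT_k\Big),\qquad T=T_q .$$
Then $T\in\mathcal A$, visits to $T$ are at least $N$ apart, and $X_0\subset\bigcup_{|j|<N}f^jT$. Let $T_{D,n}$ be the set of points of $T\cap D$ whose first return to $T$ occurs at time $n$. The *levels*
$$f^jT_{D,n},\qquad N\le n<2N,\quad 0\le j<n,$$
are disjoint elements of $\mathcal A$.

Suppose that $f^jx\in X_0$ for all $|j|\le N$. Then $x$ has consecutive visit times $a\le0<b$ to $T$, with $a>-2N$. If $b-a\ge2N$, the time $a+N\in(-N,N]$ is at distance at least $N$ from every visit, which is impossible since $f^{a+N}x\in X_0$. Thus $x$ lies in a level. It follows that the complement of the levels has measure less than $\delta$ for every $\mu\in\mathcal M$.

Define $\rho=\omega_j^{D,n}$ on $f^jT_{D,n}$, and $\rho=0$ outside the levels. For $x\in T_{D,n}$, replacing $\omega^{D,n}$ by $\bar\rho(x)$ changes at most $2r$ terms in (4). By invariance of $\mu$,
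$$\Big|\int\Phi_l(x,\bar\rho(x))\,d\mu\Big|\le\delta+\sum_{D,n}\mu(T_{D,n})(\delta n+4r)\le3\delta .$$

Finally, $\rho$ is locally constant outside a closed null set. By Lemma 2.1 and the Tietze theorem, some $\sigma\in C(X,Q)$ agrees with $\rho$ outside a set of measure less than $\delta/(2r+1)$ for all $\mu\in\mathcal M$. Replacing $\rho$ by $\sigma$ changes each integral by at most $2\delta$. $\square$

We now introduce the perturbations. Let $R_\theta$ be the rotation by $\theta$, and let
$$U(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad W(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix}.$$
Fix a compact interval $\Theta$ and a map $G:X\times\Theta\times Q\to SL(2,\mathbb R)$ of one of two types:

(I) $d=2$ and $G(x,\theta,(s,t))=R_\theta U(s)W(t)A(x)$, for a cocycle $A$;

(II) $d=1$ and $G(x,\theta,s)=S(\theta-V_0(x)-s)$, for some $V_0\in C(X,\mathbb R)$.

Choose $K\ge1$ with $\|G\|\le e^K$. For $y=(x,\omega)\in Y$ put
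$$G^n_\theta(y)=G(f^{n-1}x,\theta,\omega_{n-1})\cdots G(x,\theta,\omega_0),\qquad h_n(y,\theta)=\log\|G_\theta^n(y)\| .$$

Our noise is $\xi=\sum_{k\ge1}2^{-k}\eta^{(k)}$, where the $\eta^{(k)}$ are independent copies of $\eta$. Its coordinates $\xi_j\in Q$ are independent and identically distributed, and

$$(5)\qquad \xi=\tfrac12\eta+\tfrac12\xi',$$

where $\eta=\eta^{(1)}$ and $\xi'$ is a copy of $\xi$ independent of $\eta$. For $0<\varepsilon\le1$ and $\sup_j|\omega_j|\le1-\varepsilon$, define the continuous function
$$h_n^\varepsilon(x,\omega,\theta)=\mathbb E\,h_n(x,\omega+\varepsilon\xi,\theta).$$

**Lemma 2.4.** *There are $c(\varepsilon)>0$ and $C(\varepsilon)=C_1(1+|\log\varepsilon|)$ such that, for all $x,\omega,\theta$ as above, all $n\ge1$ and all unit vectors $v$,*
$$\mathbb E\log|G^n_\theta(x,\omega+\varepsilon\xi)v|\ge h_n^\varepsilon(x,\omega,\theta)-C(\varepsilon),\qquad h^\varepsilon_{2n}(x,\omega,\theta)\ge2n\,c(\varepsilon).$$

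*Proof.* Condition on $\xi'$ in (5) and, for type (I), also on the $\eta_j$ with $j$ odd. The product of the factors at times $2j$ and $2j+1$ then has the form
$$M_j\,U(s_j)W(t_j)\,M_j' ,$$
where $M_j,M'_j$ are fixed and uniformly bounded, and the $s_j,t_j$ are independent and uniform in $[-\varepsilon/2,\varepsilon/2]$. This is clear for type (I). For type (II) it follows from
$$S(a+s)S(b-t)=U(a)\,U(s)W(t)\,S(0)S(b).$$

The first inequality is trivial for $n=1$. For $n\ge2$ write the whole product as $M\,U(s_0)W(t_0)M_0'$, with $M$ independent of $(s_0,t_0)$, and condition on $M$. Choose a unit vector $w$ with $|Mz|\ge\|M\|\,|\langle z,w\rangle|$ for all $z$. The four coefficient matrices of
$$U(s)W(t)=\begin{pmatrix}1+st&s\\t&1\end{pmatrix}$$
span the space of $2\times2$ matrices. So for unit vectors $z,w$, the largest coefficient of the polynomial $\langle U(s)W(t)z,w\rangle$ is bounded away from zero in absolute value. Apply in each variable the elementary estimate
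$$\mathbb E\log|\alpha+\beta s_0|\ge\log\max(|\alpha|,|\beta|)-\text{const}\cdot(1+|\log\varepsilon|).$$
Since the norm of the whole product is at most a constant times $\|M\|$, the first inequality follows.

For the second we use the unitary representation method of Furstenberg; see [13] for nonstationary products. Let $\pi(g)\phi=\phi\circ g^{-1}$ on $L^2(\mathbb R^2)$, and put $\Pi_U=\mathbb E\,\pi(U(s_0))$ and $\Pi_W=\mathbb E\,\pi(W(t_0))$. We claim that $\kappa=\|\Pi_U\Pi_W\|<1$.

Otherwise there are unit vectors $\phi_k$ with $\|\Pi_U\Pi_W\phi_k\|\to1$, and hence $\|\Pi_W\phi_k\|\to1$. In the spectral representation of the group $\pi(W(t))$, the operator $\Pi_W$ is multiplication by $\sin(\varepsilon a/2)/(\varepsilon a/2)$. So the spectral measures of $\phi_k$ concentrate at $a=0$, which gives
$$\pi(W(1))\phi_k-\phi_k\to0,\qquad \Pi_W\phi_k-\phi_k\to0 .$$
Then $\|\Pi_U\phi_k\|\to1$, and likewise $\pi(U(1))\phi_k-\phi_k\to0$. Project the measures $|\phi_k|^2dz$ to the projective line. Any accumulation point is invariant under both $U(1)$ and $W(1)$. This is impossible, because these are parabolic maps with different fixed points.

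Now let $\phi$ be the normalized indicator function of the unit disc. The intersection of the disc with its image under $g$ contains an ellipse with semiaxes $1$ and $\|g\|^{-1}$, so $\langle\pi(g)\phi,\phi\rangle\ge\|g\|^{-1}$. By independence, $\mathbb E\|G_\theta^{2n}\|^{-1}\le\kappa^n$. Jensen's inequality gives the result, with $c(\varepsilon)=-\frac12\log\kappa$. $\square$

Apply the first inequality to the direction of the longest image of a unit vector under the first $m$ factors. Together with submultiplicativity of the norm, this gives

$$(6)\qquad -C(\varepsilon)\le h^\varepsilon_{m+n}-h^\varepsilon_m-h^\varepsilon_n\circ F^m\le0 .$$

The last lemma is a standard monotonicity argument. We identify the projective line with $\mathbb R/\pi\mathbb Z$.

**Lemma 2.5.** *Let $A,B$ be cocycles such that the directions $A(x)e$ and $B(x)e$ are at distance less than $\theta_0$ for all $x$ and all directions $e$. If $R_\theta B$ is uniformly hyperbolic for all $|\theta|\le\theta_0$, then so is $A$.*

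*Proof.* The invariant directions $e^u_\theta(x)$ and $e^s_\theta(x)$ of $R_\theta B$ are differentiable in $\theta$, with bounded derivatives. Both satisfy $e_\theta(fx)=\theta+B(x)e_\theta(x)$. Hence $\dot e(fx)=1+b(x)\dot e(x)$, where $b(x)>0$ is the derivative of the projective action of $B(x)$ at $e_\theta(x)$. Iterating backward for $e^u$ and forward for $e^s$ gives $\dot e^u\ge1$ and $\dot e^s<0$.

The two directions never coincide, so $I(x)=\{e^u_\theta(x):|\theta|\le\theta_0\}$ is a proper closed arc, depending continuously on $x$. Its image $B(x)I(x)=\{e^u_\theta(fx)-\theta:|\theta|\le\theta_0\}$ is the arc $I(fx)$ shortened by $\theta_0$ at each end. Thus $A(x)I(x)$ lies in the interior of $I(fx)$, and the cone criterion gives (1). $\square$

## 3. Proofs of main results

For $u\in C(X,\mathbb R^d)$ and $\varepsilon\ge0$ with $\|u\|+\varepsilon\le1$, let $P^\mu_{u,\varepsilon}$ be the law of $(x,\bar u(x)+\varepsilon\xi)$, where $x$ has law $\mu$ and is independent of $\xi$. This defines a family of $F$ invariant measures on $Y$. For such a family $P$ consider the functions on $\Theta\times\mathcal M$
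$$\Lambda_\ell(P)(\theta,\mu)=\frac1\ell\int h_\ell(\cdot,\theta)\,dP^\mu,\qquad\Lambda(P)=\inf_\ell\Lambda_\ell(P)=\lim_{\ell\to\infty}\Lambda_\ell(P).$$
Thus $\Lambda(P_{u,0})$ is the exponent of the cocycle $x\mapsto G(x,\theta,u(x))$. For $P=P_{u,\varepsilon}$ with $\varepsilon>0$, Lemma 2.4 and (6) give

$$(7)\qquad c(\varepsilon)\le\Lambda(P)\le\Lambda_\ell(P)\le\Lambda(P)+C(\varepsilon)/\ell .$$

In particular $\Lambda(P)$ is continuous. With $\sigma_i$ from Lemma 2.3, define the *successors* of $P$ by
$$P'_i=P_{u'_i,\,\varepsilon/2},\qquad u'_i=u+\tfrac\varepsilon2\sigma_i .$$

**Proposition 3.1.** *We have $P'_i\Rightarrow P$. Moreover $\Lambda_\ell(P_i')\to\Lambda_\ell(P)$ for each $\ell$, and $\Lambda(P_i')\to\Lambda(P)$, uniformly on $\Theta\times\mathcal M$.*

*Proof.* Given $\Phi\in C(Y)$, apply Lemma 2.3 to the function
$$(x,\omega)\mapsto\mathbb E\,\Phi\big(x,\bar u(x)+\tfrac\varepsilon2\omega+\tfrac\varepsilon2\xi\big)$$
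and use (5). This proves the first assertion. The second follows because $\{h_\ell(\cdot,\theta):\theta\in\Theta\}$ is compact in $C(Y)$. The third follows from the second and (7), since $C(\varepsilon/2)$ does not depend on $i$. $\square$

**Proposition 3.2.** *For every $\varepsilon_0\in(0,1]$ there is a continuous $u$ with $\|u\|\le\varepsilon_0$ such that $\Lambda(P_{u,0})$ is continuous and positive on $\Theta\times\mathcal M$.*

*Proof.* Put $\varepsilon_n=2^{-n}\varepsilon_0$, $\gamma_n=2^{-n-1}c(\varepsilon_0)$ and $u_0=0$. We construct $P_n=P_{u_n,\varepsilon_n}$ inductively. Once $u_n$ is known, choose $\ell_n>C(\varepsilon_n)/\gamma_n$ and set
$$\varphi_n(x,\theta)=\frac1{\ell_n}h^{\varepsilon_n}_{\ell_n}(x,\bar u_n(x),\theta),\qquad\hat\varphi_n(\theta,\mu)=\int\varphi_n(\cdot,\theta)\,d\mu .$$
Thus $\hat\varphi_n=\Lambda_{\ell_n}(P_n)$. We require that on $\Theta\times\mathcal M$

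$$(8)\qquad|\Lambda(P_n)-\hat\varphi_k|<\gamma_k\quad\text{and}\quad\Lambda_{\ell_k}(P_n)<\hat\varphi_k+\gamma_k\qquad\text{for }0\le k\le n .$$

For $k=n$ this follows from (7). These are finitely many strict inequalities between continuous functions on a compact space. By Proposition 3.1 they remain true for every successor of $P_n$ of sufficiently large index. Let $P_{n+1}$ be any such successor.

Since $\|u_{n+1}-u_n\|\le\varepsilon_{n+1}$, the $u_n$ converge uniformly to some $u$ with $\|u\|\le\varepsilon_0$, and $P_n\Rightarrow P_\infty:=P_{u,0}$. For each $\ell$,

$$(9)\qquad\Lambda_\ell(P_\infty)=\lim_n\Lambda_\ell(P_n)\ge\limsup_n\Lambda(P_n).$$

Hence $\Lambda(P_\infty)\ge\hat\varphi_k-\gamma_k$. Also $\Lambda(P_\infty)\le\Lambda_{\ell_k}(P_\infty)\le\hat\varphi_k+\gamma_k$. Therefore

$$(10)\qquad|\Lambda(P_\infty)-\hat\varphi_k|\le\gamma_k\quad\text{for all }k .$$

This proves continuity, and $k=0$ gives $\Lambda(P_\infty)\ge c(\varepsilon_0)/2$. $\square$

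*Proof of Theorem B.* Suppose that $A$ is not uniformly hyperbolic. Take $G$ of type (I), with $\Theta=[-\theta_0,\theta_0]$. Choose $\varepsilon_0$ so small that $U(s)W(t)$ moves every direction by less than $\theta_0$ when $|s|,|t|\le\varepsilon_0$. With $u$ from Proposition 3.2, put $B_0(x)=G(x,0,u(x))$.

The exponents $L(R_\theta B_0,\mu)$ are bounded below by a positive constant on $\Theta\times\mathcal M$. By Lemma 2.5, some $B=R_\theta B_0$ with $\theta\in\Theta$ is not uniformly hyperbolic. It is as close to $A$ as we wish when $\theta_0$ and $\varepsilon_0$ are small. $\square$

*Proof of Theorem A.* A uniform cocycle with positive exponent satisfies (1). So the cocycles given by Theorem B in case (a) are nonuniform. They accumulate on every cocycle that is not uniformly hyperbolic, for example on the constant identity.

Conversely, if $A$ is uniformly hyperbolic, then $\log\|A^n\|$ differs by a bounded amount from a Birkhoff sum of the continuous function $\log\|A|_{e^u}\|$. By unique ergodicity $A$ is uniform. Since uniform hyperbolicity is open, $A$ is not a limit of nonuniform cocycles. $\square$

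For Theorem C we need an estimate along individual orbits that is uniform among successors. For $\varphi\in C(X\times\Theta)$ define $\hat\varphi$ as above, and put
$$\varphi^{(m)}(x,\theta)=\sum_{j=0}^{m-1}\varphi(f^jx,\theta),\qquad Z(\varphi,\gamma,M)=\bigcup_{m\ge M}\big\{|h_m-\varphi^{(m)}|\ge\gamma m\big\}\subset Y\times\Theta .$$
We write $Z_\theta\subset Y$ for the section of a set $Z$ at $\theta$.

**Proposition 3.3.** *Let $P=P_{u,\varepsilon}$ with $\varepsilon>0$, and suppose that $|\Lambda(P)-\hat\varphi|<\gamma$ on $\Theta\times\mathcal M$. For each $\delta\in(0,1)$ there is $M$ such that*
$$P^\mu\big(Z(\varphi,\gamma,M)_\theta\big)\le\delta\quad\text{for all }\theta,\mu,$$
*and the same bound, with the same $M$, holds for all $P_i'$ with $i$ large.*

*Proof.* Choose $t>0$ with $|\Lambda(P)-\hat\varphi|<\gamma-4t$. Let $\nu^\mu$ be the law of $(x,\bar u(x)+\frac\varepsilon2\eta)$, and let $\nu_i^\mu$ be the law of $(x,\bar u_i'(x))$. Then $\nu_i\Rightarrow\nu$ by Lemma 2.3. Adding independent noise $\frac\varepsilon2\xi$ turns $\nu$ into $P$ and $\nu_i$ into $P_i'$. Write
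$$g_n=h_n^{\varepsilon/2},\qquad C=C(\varepsilon/2),\qquad\beta_n=\big(|g_n-\varphi^{(n)}|-(\gamma-4t)n\big)^+ .$$

By (6), the continuous functions $b_n(\theta,\mu)=C+\int\beta_n\,d\nu^\mu$ form a subadditive sequence. If $\mu$ is ergodic, so is $\nu^\mu$, being a factor of the product of $\mu$ with a Bernoulli measure. The theorems of Kingman and Birkhoff then give $g_n/n\to\Lambda(P)$ and $\varphi^{(n)}/n\to\hat\varphi$ almost everywhere, so $b_n/n\to0$. Ergodic decomposition extends this to all $\mu\in\mathcal M$. By Lemma 2.2 we can fix $\ell$ with
$$b_\ell<t\delta\ell/2\quad\text{on }\Theta\times\mathcal M .$$
In particular $C<t\ell$. The displayed inequality persists when $\nu$ is replaced by $\nu_i$ with $i$ large.

Fix $\theta$, $\mu$ and one of these measures. By the maximal ergodic inequality for $F^\ell$, outside a set of $y$ of measure at most $\delta/2$ we have $\sum_{j<q}\beta_\ell(F^{j\ell}y)\le tq\ell$ for all $q\ge1$. For such $y=(x,\omega)$,

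$$(11)\qquad\Big|\sum_{j<q}g_\ell(F^{j\ell}y)-\varphi^{(q\ell)}(x)\Big|\le(\gamma-3t)q\ell\quad\text{for all }q\ge1 .$$

Put $\tilde y=(x,\omega+\frac\varepsilon2\xi)$. For a fixed unit vector $v$,
$$\sum_{j<q}\log\frac{|G_\theta^{(j+1)\ell}(\tilde y)v|}{|G_\theta^{j\ell}(\tilde y)v|}\ \le\ h_{q\ell}(\tilde y)\ \le\ \sum_{j<q}h_\ell(F^{j\ell}\tilde y).$$
All summands are bounded in absolute value by $K\ell$. Those on the right are independent, with means $g_\ell(F^{j\ell}y)$. By Lemma 2.4, those on the left have conditional means at least $g_\ell(F^{j\ell}y)-C$, given the noise before time $j\ell$. Azuma's inequality [18] shows that
$$\Big|h_{q\ell}(\tilde y)-\sum_{j<q}g_\ell(F^{j\ell}y)\Big|\le2tq\ell$$
except with probability at most $2e^{-t^2q/(8K^2)}$.

Choose $q_0$ so that these probabilities sum to less than $\delta/2$ over $q\ge q_0$. By (11), with probability at least $1-\delta$ we have $|h_{q\ell}-\varphi^{(q\ell)}|\le(\gamma-t)q\ell$ for all $q\ge q_0$. Passing from $q\ell$ to $m\in[q\ell,(q+1)\ell)$ costs at most $(K+\|\varphi\|)\ell$. So any $M>\max\{q_0\ell,(K+\|\varphi\|)\ell/t\}$ works. $\square$

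We shall use three classical facts. The first two concern Schrödinger operators on $\ell^2(\mathbb Z)$ with bounded potential. Combining them to obtain localization is the method of Kotani and Simon–Wolff; see [9, 21].

- *Spectral averaging* [21]. If $\rho_s$ is the spectral measure of a basis vector after $s$ is added to the potential at that site, then $\int_{\mathbb R}\rho_s\,ds$ is Lebesgue measure.
- *Generalized eigenfunctions* [9]. The sum of the spectral measures of two consecutive basis vectors has maximal spectral type. For almost every $E$ with respect to it, $H\psi=E\psi$ has a nonzero polynomially bounded solution.
- *Ruelle's theorem* [20]. If $(M_j)$ is bounded in $SL(2,\mathbb R)$ and $\frac1m\log\|M_m\cdots M_1\|\to L>0$, then $\frac1m\log|M_m\cdots M_1v|$ tends to $-L$ for the nonzero vectors $v$ of one line, and to $L$ for all vectors outside it.

*Proof of Theorem C.* Given $V_0$, take $G$ of type (II) with $\Theta=[-\|V_0\|-4,\|V_0\|+4]$, and write $E$ for $\theta$. We repeat the construction of Proposition 3.2 with two further requirements, (13) and (14) below, and set $V=V_0+u$. Each requirement will be met by all successors of sufficiently large index, so they can be imposed together. Since $\varepsilon_0$ is arbitrary, the resulting potentials are dense.

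*Positivity.* Property 1 holds on $\Theta$ by Proposition 3.2. Outside the interior of $\Theta$ we have $|E-V|\ge3$. There the cocycle is uniformly hyperbolic, so its exponent is continuous, and it is at least $\log2$.

*Localization.* For $y=(x,\omega)$ consider the operator with potential $V_0(f^jx)+\omega_j$. Let $\rho_y$ be the average of its spectral measures at the sites $-1$ and $-2$. This is a probability measure on $\Theta$ that depends continuously on $y$. For a family $P$ define a family on $Y\times\Theta$ by
$$\widetilde P^\mu(dy,dE)=P^\mu(dy)\,\rho_y(dE).$$
This operation preserves the convergence $\Rightarrow$.

A set $Z=Z(\varphi,\gamma,M)$ does not depend on $\omega_{-1}$ or $\omega_{-2}$. By (5), the density of $\varepsilon\xi_j$ is at most $1/\varepsilon$. Spectral averaging at these two sites therefore gives

$$(12)\qquad\widetilde P^\mu_{u,\varepsilon}(Z)\le\frac1\varepsilon\int_\Theta P^\mu_{u,\varepsilon}(Z_E)\,dE .$$

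At stage $n$ we now also choose an integer $M_n$, and require that

$$(13)\qquad\sup_\mu\widetilde P_n^\mu\big(Z(\varphi_k,\gamma_k,M_k)\big)<2^{-k}\qquad\text{for }0\le k\le n .$$

For $k=n$ this holds when $M_n$ is large, by (8), Proposition 3.3 and (12).

To see that (13) passes to successors, fix $k\le n$ and let $s>0$ be the difference between its two sides. By the same three facts there is $M>M_k$ such that
$$\sup_\mu\widetilde{P'_i}{}^{\mu}\big(Z(\varphi_k,\gamma_k,M)\big)<s/2\quad\text{for all large }i .$$
The rest of $Z(\varphi_k,\gamma_k,M_k)$ lies in the closed set
$$\bigcup_{M_k\le m<M}\big\{|h_m-\varphi_k^{(m)}|\ge\gamma_km\big\}.$$
By Lemma 2.1, for large $i$ the supremum over $\mu$ of the measure of this set is less than $2^{-k}-s/2$. This preserves (13).

The set where $|h_m-\varphi_k^{(m)}|>\gamma_km$ for some $m\ge M_k$ is open. By (13), its $\widetilde P^\mu_\infty$ measure is at most $2^{-k}$. By the Borel–Cantelli lemma, almost every $(y,E)$ belongs to only finitely many of these sets.

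Let $\mu\in\mathcal M$ be ergodic. If $x$ is generic for $\mu$, then $\varphi_k^{(m)}(x,E)/m\to\hat\varphi_k(E,\mu)$ for all $k$ and all $E$. Using (10), we conclude that for $\mu$ almost every $x$ and spectrally almost every $E$,
$$\frac1m\log\big\|S(E-V(f^{m-1}x))\cdots S(E-V(x))\big\|\longrightarrow L_V(E,\mu).$$

The transfer matrices toward $-\infty$ are obtained by replacing $f$ with $f^{-1}$ and $\omega_j$ with $\omega_{-j}$. The same functions $\sigma_i$ satisfy Lemma 2.3 for this reflected system. The functions $\Lambda_\ell$ and $\Lambda$ are unchanged, because $S(a)^{T}=DS(a)D$ with $D=\operatorname{diag}(1,-1)$, so that reversing a product preserves its norm. We may therefore impose (13) for the reflected system too, and obtain the same limit toward $-\infty$.

For such $x$ and $E$, Ruelle's theorem forces a nonzero polynomially bounded solution to decay at both ends at the rate $L_V(E,\mu)$. Hence spectrally almost every $E$ is an eigenvalue, and the spectrum is pure point. Every eigenvalue is simple and is an atom of the maximal spectral measure, so every eigenfunction has this decay. This is property 2.

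*The spectrum.* Let $\Sigma(u)$ be the $\mu_0$ almost sure spectrum for $V_0+u$. The Hausdorff distance between $\Sigma(u)$ and $\Sigma(u')$ is at most $\|u-u'\|$. Put $J_n=\Sigma(u_n)+[-\varepsilon_n/2,\varepsilon_n/2]$, so that $\Sigma(u_{n+1})\subset J_n$. Our last requirement is

$$(14)\qquad J_n\subset J_{n+1}.$$

To check it, let $E'=E+\varepsilon_nt/2$, with $E\in\Sigma(u_n)$ and $|t|\le1$. Let $H_{x}^{(n)}$ be the operator for $V_0+u_n$. Some finitely supported unit vector $\psi$ satisfies $\|(H_x^{(n)}-E)\psi\|<\varepsilon_n/16$ on a set of $x$ of positive measure. For those $x$, if $|\omega_j-t|<1/8$ on the support of $\psi$, then
$$\big\|\big(H_x^{(n)}+\tfrac{\varepsilon_n}2\omega-E'\big)\psi\big\|<\varepsilon_n/8 ,$$
where $\omega$ acts by multiplication. This last inequality thus defines an open subset of $Y$ of positive $\mu_0\times\lambda$ measure. By Lemma 2.3, for large $i$ it holds with $\omega=\bar\sigma_i(x)$ on a set of $x$ of positive measure. Hence $E'$ is within $\varepsilon_n/8$ of $\Sigma(u_n+\frac{\varepsilon_n}2\sigma_i)$. Applying this to a finite $\varepsilon_n/8$ dense subset of $J_n$ gives (14) for all large $i$.

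Each component of $J_{n+1}$ meets $\Sigma(u_{n+1})\subset J_n$, so by (14) it contains a component of $J_n$. By induction it contains one of the finitely many intervals that make up $J_0$. Finally $\Sigma(u)$ is the Hausdorff limit of the $J_n$, which is the closure of their union. So it is a union of nondegenerate intervals, no more numerous than those of $J_0$. $\square$

For $V_0=0$ we have $J_0=[-2-\varepsilon_0/2,\,2+\varepsilon_0/2]$, which proves Corollary D.

*Proof of Theorem E.* After a first approximation, we may take $G$ to be defined by a smooth $A$ or $V_0$. We replace Lemma 2.3 by a quantitative construction. Implied constants depend only on $X$, $G$ and (3).

Let $P=P_{u,\varepsilon}$, $\ell\ge1$ and $0<\delta<1/4$. We claim that there is a smooth $\sigma:X\to Q$ with

$$(15)\qquad\sup_\theta\big|\Lambda_\ell(P_{u+\varepsilon\sigma/2,\,\varepsilon/2})-\Lambda_\ell(P)\big|=O(\delta),\qquad\|\sigma\|_{C^k}\le C_k(\ell/\delta)^{pk}\quad(k\ge1),$$

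where $p$ and $C_k$ do not depend on $u,\varepsilon,\ell,\delta$.

Embed $X$ in a Euclidean space and take a grid of cubes $\Delta_a$ of side $r$. By averaging over translations of the grid, we can arrange that the layer of points within $r\delta/\ell$ of a face has measure $O(\delta/\ell)$. Let $0\le\chi_a\le1$ be a smooth function supported in $\Delta_a$, equal to $1$ on the part of $\Delta_a$ outside the layer, with $\|\chi_a\|_{C^k}\le C_k(r\delta/\ell)^{-k}$. Set
$$\sigma=\sum_a\zeta_a\chi_a ,$$
where the $\zeta_a$ are independent and uniform in $Q$. Let $\Gamma_\theta$ be the random value of $\Lambda_\ell(P_{u+\varepsilon\sigma/2,\varepsilon/2})$ at $\theta$.

By (3), outside a set of $x$ of measure $O(\delta+\ell^{\tau+2}r^{1/\tau})$, the points $x,\dots,f^{\ell-1}x$ avoid the layer and lie in distinct cubes. For those $x$ the values $\sigma(f^jx)$, $0\le j<\ell$, are independent and uniform. Hence, by (5),
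$$|\mathbb E\,\Gamma_\theta-\Lambda_\ell(P)(\theta,\mu)|=O(\delta+\ell^{\tau+2}r^{1/\tau}).$$

The points of a cube that do not return to it within $N$ steps have measure at most $1/N$. So (3) gives $\mu(\Delta_a)\le1/N+O(N^{\tau+1}r^{1/\tau})$ for every $N$, and thus $\max_a\mu(\Delta_a)=O(r^\alpha)$ for some $\alpha>0$. Changing one $\zeta_a$ changes $\Gamma_\theta$ by at most $K\ell\mu(\Delta_a)$. The bounded differences inequality [18] gives
$$\operatorname{Prob}\big(|\Gamma_\theta-\mathbb E\,\Gamma_\theta|>\delta\big)\le2\exp\Big(-\frac{2\delta^2}{K^2\ell^2\sum_a\mu(\Delta_a)^2}\Big)\le2\exp\big(-\text{const}\cdot\delta^2\ell^{-2}r^{-\alpha}\big).$$
Both $\Gamma_\theta$ and $\Lambda_\ell(P)$ have Lipschitz constant $O(e^{K\ell})$ in $\theta$, so it suffices to control $O(e^{K\ell}/\delta)$ values of $\theta$. Taking $r$ to be a sufficiently high fixed power of $\delta/\ell$ proves (15).

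Now start from $u_0=0$. Put
$$\varepsilon_n=2^{-n}\varepsilon_0,\qquad\delta_n=\delta_0(n+1)^{-2},\qquad\ell_n=\lceil C(\varepsilon_{n+1})/\delta_n\rceil .$$
Define $u_{n+1}=u_n+\varepsilon_{n+1}\sigma$, where $\sigma$ is given by (15) for $P_n=P_{u_n,\varepsilon_n}$, $\ell_n$ and $\delta_n$. The ratio $\ell_n/\delta_n$ grows polynomially in $n$, while $\varepsilon_n$ decays exponentially. So $u_n$ converges in $C^\infty$ to some $u$ with $\|u\|\le\varepsilon_0$.

By (7) and (15), $|\Lambda(P_{n+1})-\Lambda(P_n)|=O(\delta_n)$. For small $\delta_0$ we therefore have $\Lambda(P_n)\ge c(\varepsilon_0)/2$ for all $n$, and (9) gives $\Lambda(P_{u,0})\ge c(\varepsilon_0)/2$. For type (II), the energies outside $\Theta$ are handled as in Theorem C. For type (I), we conclude as in Theorem B, applying Lemma 2.5 to the original cocycle. $\square$

## 4. Final remarks

We close with some comments on the hypotheses.

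**Periodic points.** If $X$ is a single periodic orbit, every cocycle is uniform by the spectral radius formula. So the nonatomic hypothesis cannot be dropped from Theorem A. Likewise, a periodic operator has zero exponent on its spectrum. Hence property 1 of Theorem C cannot hold for all invariant measures when $f$ has a periodic point.

**Continuous splittings.** Theorem C of [1] deduces uniform hyperbolicity from hyperbolicity on a set of total probability, provided there is a continuous invariant splitting. Particular diffeomorphisms for which the conclusion fails without that hypothesis were given in [8]. Theorem B shows that, for linear cocycles, the hypothesis is needed over every system of type (b).

**Regularity.** The density in Theorem E refers to the uniform norm. It cannot hold in the analytic norm, since analytically small potentials over a Diophantine circle rotation have absolutely continuous spectrum [7], and hence zero exponent at some energies. We do not claim properties 2 and 3 of Theorem C for the smooth potentials of Theorem E.
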